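\documentclass{amsart}

\usepackage{microtype}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{lemma*}{Lemma}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ot}{\otimes}
\newcommand{\rA}{\mathrm{A}}
\newcommand{\rC}{\mathrm{C}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rT}{\mathrm{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\Wbar}{\overline{W}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\cosk}{cosk}

\title[An effective classification of homotopy types]{An effective classification of homotopy types:\\Tensors and suspensions}
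\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To a simply connected finite complex of bounded dimension we attach, in polynomial time, a single integer $3$-tensor that determines its homotopy type and all of its localizations.
Deciding homotopy equivalence is therefore exactly as hard as deciding isomorphism of cup products.
For suspensions, and throughout the stable range, we decide it in polynomial time.
\end{abstract}

\maketitle

\section{Introduction}\label{s:introduction}

Steenrod's cup-$i$ products \cite{Ste47} were the first in a long sequence of cochain operations designed to see more of a space than its cup product
\[
\rH^i(X) \ot \rH^j(X) \to \rH^{i+j}(X).
\]
After them come the operations at odd primes, and then the cochains enforcing the Cartan and Adem relations, from which secondary operations are built.
At the prime $2$ these cochains were made explicit in \cite{Med20, BMM21}.
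At odd primes, Medina-Mardones and Cantero-Mor\'an constructed Cartan coboundaries that a computer can evaluate simplex by simplex \cite{MC23}.
By a theorem of Mandell \cite{Man06}, the entire infinite hierarchy determines the homotopy type of a simply connected finite complex.

A basic reason for making these operations effective is to tell spaces apart.
We ask how hard this task is, and how much of its difficulty is due to the operations beyond the cup product.
Call a finite simplicial complex an \textit{$(n,k)$-complex} if it is $(n-1)$-connected and has dimension at most $n+k$, where $n \geq 2$.
Whitehead and Chang classified these for $k = 2$ by means of cohomology operations \cite{Whi49, Cha50}, and Baues and Hennes treated $k = 3$ in the stable range \cite{BH91}.
From $k = 4$ on, even the stable classification is wild \cite{Dro04}.

We prove that all of the computational difficulty is already present in the cup product.
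Fix any $k$, and let $n$ be arbitrary.

\begin{enumerate}
\item \textit{One tensor is a complete invariant} (\S\ref{ss:main}).
From an $(n,k)$-complex $X$ with at most $N$ simplices we construct, in time polynomial in $N$, an integer $3$-tensor $\rT_N(X)$ such that
\[
X \simeq Y \iff \rT_N(X) \cong \rT_N(Y).
\]
The same tensor classifies $X$ rationally and at every set of primes.
It can be realized by the cup product of a simply connected $4$-dimensional complex.

\item \textit{Suspensions are classified in polynomial time} (\S\ref{ss:algorithm}).
A deterministic polynomial time algorithm decides whether two $(n,k)$-complexes are homotopy equivalent, provided one of them is given as a suspension.
\end{enumerate}

Together, these results determine the complexity of the problem for every pair $(n,k)$.
Homotopy equivalence of $(n,k)$-complexes is
\[
\begin{cases}
\text{decidable in polynomial time} & \text{if } k < n, \\
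\text{polynomial time equivalent to isomorphism of integer tensors} & \text{if } k \geq n.
\end{cases}
\]
The second case is the one in which nonzero cup products can occur, and it is at least as hard as graph isomorphism.
The degrees of our polynomials grow quickly with $k$, and we make no claim of practicality.

Brown decided homotopy equivalence for simply connected complexes with finite homotopy groups \cite{Bro57}.
Nabutovsky and Weinberger did so for all simply connected finite complexes \cite{NW99}, using the algorithms of Grunewald and Segal for arithmetic groups \cite{GS80}.
\v{S}imkov\'a treated $H$-spaces, stable equivalence, and rational equivalence \cite{Sim24, Sim25}.
These are decidability results.
Polynomial time algorithms are known in fixed dimension for homotopy groups and Postnikov systems \cite{Cad14a}.
The extension problem changes from polynomial to undecidable at the edge of the stable range \cite{Cad14a, Cad14b}, and our dichotomy is a counterpart of this fact for homotopy types.

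We do not construct the higher coboundaries one at a time.
Instead we use a nilpotent quotient of Kan's loop group, which by a theorem of Curtis \cite{Cur65} carries all of the necessary information.
Adding trivial cells, as in Whitehead's simple homotopy theory, turns homotopy equivalences into isomorphisms of these quotients.
That systems of tensors over a field can be compressed into one tensor is due to Futorny, Grochow, and Sergeichuk \cite{FGS19}.
The resulting complexity theory is developed in \cite{GQ23} and, over commutative rings, in \cite{GQSS25}.
We prove the version needed here directly.
Our use of determinants for suspensions follows the study of the genus by Zabrodsky \cite{Zab74} and by Drozd and Kolesnyk \cite{DK12}.

\subsection*{Outline}

Section~\ref{s:preliminaries} reviews loop groups and the Magnus embedding.
Section~\ref{s:diagrams} shows that a finite diagram of rings is a complete invariant.
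In Section~\ref{s:effective} this diagram is turned into a tensor, and tensors are turned back into complexes.
Section~\ref{s:suspensions} contains the algorithm for suspensions and the dichotomy.
An algebraic lemma used in Section~\ref{s:effective} is proved in Section~\ref{s:postponed}.

\section{Preliminaries}\label{s:preliminaries}

We fix an integer $k \geq 0$, on which all implicit constants and polynomials may depend, and we write
\[
d = n+k, \qquad c = 2^{k+1}.
\]
The letter $\Lambda$ denotes a subring of $\Q$, and $X_\Lambda$ is the corresponding localization of a simply connected space $X$.
The case $\Lambda = \Z$ is allowed.

\subsection{Complexes and tensors}\label{ss:inputs}

A simplicial complex is given by the list of its simplices, and $N$ denotes a bound on their number.
Its connectivity is a promise that the algorithms do not check.
A non-contractible $(n,k)$-complex has a simplex of dimension at least $n$, so we may and do assume that $2^n \leq N$.
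In particular, $2^d = O(N)$.
We write $\rC(X)$ for the reduced normalized chains of a pointed simplicial set.
Kernels, Smith normal forms, and homology groups with generators can be computed in polynomial time \cite{KB79}.

A \textit{tensor} is a bilinear map $t \colon U \times V \to W$ of finitely generated free abelian groups, given by the full list of its structure constants in binary.
Its \textit{format} is the triple of ranks.
Two tensors are \textit{isomorphic over $\Lambda$} if
\[
h\big(t(u,v)\big) = t'\big(f(u), g(v)\big)
\]
for some $\Lambda$-linear isomorphisms $f,g,h$ between the respective scalar extensions.
All reductions between decision problems are polynomial time many-one reductions.

\subsection{Loop groups}\label{ss:loop groups}

Let $X$ be a simplicial set with one vertex.
Its Kan loop group $GX$ is the free simplicial group generated in degree $q$ by $X_{q+1} \setminus s_0 X_q$.
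A face of a generator is a word of length at most two.
The functor $G$ is left adjoint to the classifying space functor $\Wbar$, and the unit $X \to \Wbar GX$ is a weak equivalence.
The normalized complex of the abelianization $(GX)_\ab$ is $\rC(X)$ shifted down by one.
The induced map $X \to \Wbar (GX)_\ab$ is the Hurewicz map into the reduced free simplicial abelian group on $X$.
A surjection of simplicial groups is a Kan fibration, and so is its image under $\Wbar$.
These facts can be found in \cite{Cur71, GJ99}.

Let $\Gamma_1 \supseteq \Gamma_2 \supseteq \dotsb$ denote the lower central series.

\begin{theorem*}[Curtis \cite{Cur65}]
If $G$ is an $r$-connected free simplicial group, where $r \geq 0$, then $\Gamma_{2^j} G$ is $(r+j)$-connected.
\end{theorem*}

The loop group of an $(n-1)$-connected space is $(n-2)$-connected.
Hence its subgroup $\Gamma_c$ is $(d-1)$-connected.
It matters for us that $c$ does not depend on $n$.

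\subsection{Magnus rings}\label{ss:magnus}

For a group $F$ with augmentation ideal $I \subset \Z[F]$ let
\[
\rA(F) = \Z[F]/I^c.
\]
We use the letter $I$ also for the augmentation ideal of $\Lambda \ot \rA(F)$, which is its set of nilpotent elements.

Suppose that $F$ is free on a finite set.
Then $\rA(F)$ has as a basis the noncommutative monomials of degree less than $c$ in the elements $b-1$, for $b$ a generator.
The ring $\rA(F \times F)$ is the quotient of $\rA(F) \ot \rA(F)$ by the terms of total degree at least $c$.
The two inclusions and the diagonal induce ring homomorphisms
\[
\iota_1, \iota_2, \Delta \colon \rA(F) \to \rA(F \times F).
\]
Since the images of $\iota_1$ and $\iota_2$ commute, the \textit{group-like} elements
\[
F_\Lambda = \big\{u \in 1 + I \subset \Lambda \ot \rA(F) \ :\ \Delta(u) = \iota_1(u)\,\iota_2(u)\big\}
\]
form a group.
It has a central filtration by the subgroups $F_\Lambda^j = F_\Lambda \cap (1 + I^j)$.

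\begin{lemma*}
The homomorphism $F/\Gamma_c \to F_\Lambda$ induces natural isomorphisms
\[
\Lambda \ot \Gamma_j/\Gamma_{j+1} \cong F_\Lambda^j/F_\Lambda^{j+1}
\]
for $1 \leq j < c$.
In particular, $F_\Z = F/\Gamma_c$.
\end{lemma*}

\begin{proof}
We use three classical facts \cite{Reu93}.
The map $g \mapsto g-1$ identifies $\Gamma_j/\Gamma_{j+1}$ with the degree $j$ part of the free Lie ring inside the tensor algebra on $F_\ab$.
This Lie ring is a direct summand of the tensor algebra.
Rationally, it consists of the primitive elements.

If $u \in F_\Lambda^j$, then the degree $j$ term of $u$ is primitive, so it lies in $\Lambda \ot \Gamma_j/\Gamma_{j+1}$.
Conversely, let $g \in \Gamma_j$ and $\lambda \in \Lambda$.
The binomial coefficients $\binom{\lambda}{i}$ belong to $\Lambda$, and $\sum_i \binom{\lambda}{i}(g-1)^i$ is an element of $F_\Lambda^j$ whose degree $j$ term is $\lambda \ot g$.
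\end{proof}

\section{Magnus diagrams}\label{s:diagrams}

Let $X$ be an $(n,k)$-complex with at most $N$ simplices.
By ordering its vertices and collapsing a spanning tree, we regard it as a simplicial set with one vertex.

\subsection{Padding}\label{ss:padding}

For $j \geq 1$ let $D_j$ be the quotient of the standard $(j+1)$-simplex by one of its horns.
It is contractible, it has one vertex, and $\rC(D_j)$ is the \textit{elementary complex} $\Z \xrightarrow{\cong} \Z$ in degrees $j+1$ and $j$.
Let $\rho_j \leq N$ be the rank of the differential $\rC_{j+1}(X) \to \rC_j(X)$.
We define $X^+$ to be the wedge of $X$ with $2N - \rho_j$ copies of $D_j$ for each $1 \leq j \leq d$.
Thus $X^+ \simeq X$, the complex $\rC(X^+)$ is concentrated in degrees $1$ through $d+1$, and each of its $d$ differentials has rank $2N$.

\begin{lemma*}
Let $X$ and $Y$ be $(n,k)$-complexes with at most $N$ simplices.
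Every chain homotopy equivalence $\Lambda \ot \rC(X^+) \to \Lambda \ot \rC(Y^+)$ is homotopic to an isomorphism.
\end{lemma*}

\begin{proof}
Write $C = \Lambda \ot \rC(X)$ and $C' = \Lambda \ot \rC(Y)$.
The padding is contractible, so the homotopy class of the given map is determined by its component $f \colon C \to C'$, which is an equivalence.

Let $i \colon C \to Z$ be the inclusion into the cone on the identity of $C$.
The map $(f,i) \colon C \to C' \oplus Z$ is a degreewise split injection and an equivalence.
Its cokernel $K$ is therefore contractible, and the injection splits.
We obtain an isomorphism
\[
C \oplus K \cong C' \oplus Z
\]
whose component $C \to C'$ is $f$.
The differential $Z_{j+1} \to Z_j$ has rank equal to $\rank C_j \leq N$, so all differentials on either side have rank at most $2N$.
Add the same elementary complexes to both sides until the $d$ differentials have rank exactly $2N$.

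A bounded contractible complex of finitely generated free $\Lambda$-modules is a sum of elementary ones, so it is determined by the ranks of its differentials.
The two sides are therefore identified with $\Lambda \ot \rC(X^+)$ and $\Lambda \ot \rC(Y^+)$, by isomorphisms that are the identity on $C$ and $C'$.
\end{proof}

\subsection{The diagram of a complex}\label{ss:diagram}

\begin{definition*}
Let $G = G(X^+)$.
The \textit{Magnus diagram} $\cD_N(X)$ consists of the rings $\rA(G_q)$ and $\rA(G_q \times G_q)$ for $0 \leq q \leq d$, the face and degeneracy maps between the rings $\rA(G_q)$, and the maps $\iota_1, \iota_2, \Delta$ for each $q$.
An isomorphism of such diagrams is a family of ring isomorphisms commuting with all of these maps.
\end{definition*}

The simplicial set $X^+$ has at most $(4d+1)N$ nondegenerate simplices.
So for $q \leq d$ the group $G_q$ has at most $2^{d+1}(4d+1)N$ generators, which is polynomial in $N$.
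As $c$ is a constant, the rings have polynomial rank.
Their multiplication tables and the matrices of the maps are obtained by expanding monomials.
Hence $\cD_N(X)$ can be computed in time polynomial in $N$.

\subsection{Completeness}\label{ss:completeness}

\begin{theorem*}
Let $X$ and $Y$ be $(n,k)$-complexes with at most $N$ simplices.
Then $X_\Lambda \simeq Y_\Lambda$ if and only if $\Lambda \ot \cD_N(X) \cong \Lambda \ot \cD_N(Y)$.
\end{theorem*}

\begin{proof}
Write $G = G(X^+)$ and $G' = G(Y^+)$.
Applying \S\ref{ss:magnus} in each degree gives simplicial groups $G_\Lambda$ and $G'_\Lambda$.
The simplicial abelian groups $\Gamma_j G/\Gamma_{j+1} G$ are connected, since they are the homogeneous parts of the free Lie ring on the connected group $G_\ab$.
By the lemma in \S\ref{ss:magnus} and induction along the central filtration, $G_\Lambda$ is connected and
\[
\Lambda \ot \pi_i(G/\Gamma_c) \cong \pi_i(G_\Lambda).
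\]
By Curtis' theorem, $\pi_i(G) \cong \pi_i(G/\Gamma_c)$ for $i < d$.
Passing to the $d$-coskeleton of a simplicial group preserves $\pi_i$ for $i < d$ and kills it for $i \geq d$.
Consequently, $\Wbar \cosk_d G_\Lambda$ is the $d$-th Postnikov section of $X_\Lambda$.
The same holds for $G'$ and $Y$.

Suppose that the diagrams are isomorphic.
An isomorphism preserves augmentation ideals and group-like elements, so it identifies $G_\Lambda$ with $G'_\Lambda$ in degrees at most $d$.
Hence $X_\Lambda$ and $Y_\Lambda$ have a common $d$-th Postnikov section $P$.
The map $Y_\Lambda \to P$ is $(d+1)$-connected and $\dim X \leq d$, so $X \to P$ lifts to a map $X \to Y_\Lambda$.
This lift is an isomorphism on $\rH_i(-;\Lambda)$ for $i \leq d$, because both maps to $P$ are.
The higher homology groups vanish, so $X_\Lambda \simeq Y_\Lambda$.

Conversely, suppose that $X_\Lambda \simeq Y_\Lambda$.
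The space $\Wbar G'_\Lambda$ is a $\Lambda$-local Kan complex, so there is a simplicial map
\[
\varphi \colon X^+ \to \Wbar G'_\Lambda
\]
representing the composite $X^+ \to Y_\Lambda \to \Wbar G'_\Lambda$.
Consider the fibration
\[
\pi \colon \Wbar G'_\Lambda \to \Wbar(\Lambda \ot G'_\ab).
\]
Pointed maps from $X^+$ to its base are the same as chain maps $\Lambda \ot \rC(X^+) \to \Lambda \ot \rC(Y^+)$, and homotopic chain maps give homotopic maps.
The chain map corresponding to $\pi\varphi$ induces the same map in homology as $X_\Lambda \simeq Y_\Lambda$, so it is an equivalence.
By \S\ref{ss:padding} it is homotopic to an isomorphism.
Lifting this homotopy along $\pi$, we may assume that it is an isomorphism.

Let $f \colon G \to G'_\Lambda$ be the homomorphism adjoint to $\varphi$.
It takes values in $1+I$, so it extends to ring homomorphisms
\[
\Lambda \ot \rA(G_q) \to \Lambda \ot \rA(G'_q),
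\qquad
\Lambda \ot \rA(G_q \times G_q) \to \Lambda \ot \rA(G'_q \times G'_q).
\]
These commute with faces, degeneracies, $\iota_1$, and $\iota_2$ by construction.
They commute with $\Delta$ because the values of $f$ are group-like.
By the choice of $\varphi$ they are isomorphisms on $I/I^2$.
So they are surjections between free $\Lambda$-modules of the same finite rank, and hence isomorphisms.
\end{proof}

\section{Effective constructions}\label{s:effective}

\subsection{From diagrams to products}\label{ss:products}

A \textit{system of products} is a finitely generated free abelian group $V$ with an ordered list of bilinear maps $V \times V \to V$.
An isomorphism must preserve each of them.

Given a Magnus diagram, let $V$ be the direct product of its rings.
Consider the following linear endomorphisms $\theta$ of $V$: the projection onto each factor, and each map of the diagram extended by zero on the other factors.
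Equip $V$ with its ring product and with the products
\[
(x,y) \mapsto \theta(x)\,y.
\]
An isomorphism over $\Lambda$ between two such systems preserves the ring product, hence the unit, and hence each $\theta$.
It is therefore the same as an isomorphism of diagrams over $\Lambda$.
The number of products is $O(d^2)$ and depends only on $d$.

\subsection{From products to a tensor}\label{ss:one tensor}

\begin{lemma*}
From a system of products $V$ one can construct a tensor $\rT(V)$ in polynomial time, with the following property.
For every $\Lambda$, two systems with the same number of products are isomorphic over $\Lambda$ if and only if their tensors are.
\end{lemma*}

The tensor $\rT(V)$ is the multiplication table of an associative ring, so its three ranks are equal.
We prove the lemma in Section~\ref{s:postponed}.

\subsection{From tensors to complexes}\label{ss:realization}

\begin{lemma*}
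Fix $n \geq 2$.
From a tensor $t$ one can construct an $(n,n)$-complex $K(t)$ in polynomial time, so that for tensors $t,t'$ of the same format the following are equivalent:
\begin{enumerate}
\item $t$ and $t'$ are isomorphic over $\Lambda$;
\item $K(t)_\Lambda \simeq K(t')_\Lambda$;
\item the graded $\Lambda$-algebras $\rH^*(K(t);\Lambda)$ and $\rH^*(K(t');\Lambda)$ are isomorphic.
\end{enumerate}
\end{lemma*}

\begin{proof}
Let $t \colon U \times V \to W$.
Over $\Lambda$, define its \textit{core} by dividing $U$ by the summand $\{u : t(u,-) = 0\}$ and replacing $W$ by the smallest summand containing the values of $t$.
A tensor is determined up to isomorphism by its core and its format.
Hence adding the same number of zero slices to $U$, or to $W$, does not affect whether two tensors of the same format are isomorphic.
We begin by adding $\rank W + 2$ zero slices to $U$.

Let $S$ be a wedge of $n$-spheres with $\pi_n(S) = U^* \oplus V^*$.
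The Whitehead product and the transpose $W^* \to U^* \ot V^*$ of $t$ define a homomorphism
\[
W^* \oplus (U^* \ot U^*) \to (U^* \ot V^*) \oplus (U^* \ot U^*) \to \pi_{2n-1}(S).
\]
Let $K(t)$ be obtained from $S$ by attaching $2n$-cells along the images of the basis elements.
The naturality of the Whitehead product, applied to wedges of $\Lambda$-local spheres, shows that (1) implies (2).
Clearly (2) implies (3).

We have $\rH^n = U \oplus V$ and $\rH^{2n} = W \oplus (U \ot U)$.
Up to a universal sign, the cup product is
\[
(u,v) \smile (u',v') = \Big(t(u,v') + (-1)^n\, t(u',v),\ \ u \ot u' + (-1)^n\, u' \ot u\Big).
\]
Multiplication by $(u,v)$ has rank at most $\rank W$ if $u = 0$.
Otherwise it has rank at least $\rank U - 1 > \rank W$.
So the cohomology ring determines the submodule $V$, and with it the pairing $(\rH^n/V) \times V \to \rH^{2n}$.
This pairing is $\pm t$ with zero slices added to $W$.
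Thus (3) implies (1).

It remains to triangulate $K(t)$.
Fix pointed triangulations of $S^n$ and $S^{2n-1}$, and consider five maps with source $S^{2n-1}$: the pinch map, the self-maps of degrees $2$ and $-1$, and the Whitehead products into $S^n \vee S^n$ and $S^n$.
For each of them fix a finite $2n$-dimensional simplicial complex modelling its reduced mapping cylinder.
We choose it to contain the source and the target with their fixed triangulations, the target as a full subcomplex.
By binary expansion, each attaching class is obtained from Whitehead products of basis elements through polynomially many additions, doublings, and changes of sign.
For each step glue the corresponding cylinder, along its target, to spheres constructed earlier.
This does not change the homotopy type.
Finally, attach cones to the spheres representing the attaching classes.
\end{proof}

\subsection{Main construction}\label{ss:main}

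Let $\rT_N(X)$ be the tensor associated to $\cD_N(X)$ by \S\ref{ss:products} and \S\ref{ss:one tensor}.

\begin{theorem*}
Fix $k$.
Given $n$, $N \geq 2^n$, and an $(n,k)$-complex $X$ with at most $N$ simplices, the tensor $\rT_N(X)$ can be computed in time polynomial in $N$.
For two such complexes $X,Y$ and every subring $\Lambda \subseteq \Q$,
\[
X_\Lambda \simeq Y_\Lambda \iff \rT_N(X) \text{ and } \rT_N(Y) \text{ are isomorphic over } \Lambda.
\]
Moreover, one can compute in polynomial time a simply connected $4$-dimensional complex $K_N(X)$ such that these conditions are equivalent to
\[
\rH^*\big(K_N(X);\Lambda\big) \cong \rH^*\big(K_N(Y);\Lambda\big)
\]
as graded $\Lambda$-algebras.
\end{theorem*}

\begin{proof}
The statements about $\rT_N$ follow from \S\S\ref{ss:diagram}--\ref{ss:one tensor}.
Let $K_N(X) = K(\rT_N(X))$, where the lemma in \S\ref{ss:realization} is applied with $n = 2$.
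If $\rT_N(X)$ has format $(e,e,e)$, then $\rH^2(K_N(X))$ has rank $3e+2$.
So the cohomology determines the format, and that lemma gives the last statement.
\end{proof}

\section{Suspensions}\label{s:suspensions}

In this section $A$ is a connected finite simplicial complex, regarded as a pointed simplicial set.
We assume that $\Sigma A$ and $Y$ are $(n,k)$-complexes with at most $N$ simplices.
The complex $A$ itself need not be simply connected.
Write $H$ and $H'$ for the reduced integral homology of $\Sigma A$ and $Y$, and let
\[
L(A,Y) \subseteq \Hom(H,H')
\]
be the set of graded homomorphisms induced by maps $\Sigma A \to Y$.

\subsection{Realizable homomorphisms}\label{ss:realizable}

\begin{lemma*}
The set $L(A,Y)$ is a subgroup, and generators for it can be computed in polynomial time.
\end{lemma*}

\begin{proof}
Give $Y$ a single vertex as before, and let $G = GY$.
Every class in $[\Sigma A, Y]$ is represented by a pointed simplicial map $A \to G$.
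Its effect on homology is that of the chain map determined by the composite $A \to G \to G_\ab$.
The fibration $G \to G/\Gamma_c$ has $(d-1)$-connected fiber and $\dim A < d$, so every pointed map $A \to G/\Gamma_c$ lifts to $G$.
Let $\cZ$ be the group of pointed simplicial maps $A \to G/\Gamma_c$ under pointwise multiplication.
Then $L(A,Y)$ is the image of a homomorphism $\cZ \to \Hom(H,H')$ that can be evaluated in polynomial time.
It suffices to find generators of $\cZ$.

An element of $\cZ$ assigns to each nondegenerate simplex $\sigma$ an element $x_\sigma$ of $G/\Gamma_c$ in the same degree.
The conditions are that $d_i x_\sigma = x_{d_i \sigma}$ and that the base vertex is sent to $1$.
So $\cZ$ is the equalizer of two explicit homomorphisms $\alpha, \beta \colon \cG \to \cG'$.
Here $\cG$ and $\cG'$ are products of polynomially many free nilpotent groups of class less than $c$ and polynomial rank.
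We represent their elements in the Magnus rings of \S\ref{ss:magnus}.

Define
\[
\cZ_j = \{x \in \cG : \alpha(x) \equiv \beta(x) \bmod \Gamma_j \cG'\},
\]
so that $\cZ_1 = \cG$ and $\cZ_c = \cZ$.
Since $\Gamma_j/\Gamma_{j+1}$ is central, $x \mapsto \alpha(x)\beta(x)^{-1}$ defines a homomorphism
\[
\cZ_j \to \Gamma_j \cG'/\Gamma_{j+1} \cG'
\]
with kernel $\cZ_{j+1}$.
Its values are read from the degree $j$ terms of the Magnus expansion.

Suppose that $x_1, \dots, x_r$ generate $\cZ_j$, and compute a basis for the lattice of linear relations among their images.
Then $\cZ_{j+1}$ is generated by the products $x_1^{e_1} \dotsm x_r^{e_r}$, for $(e_1, \dots, e_r)$ in this basis, together with the commutator subgroup of $\cZ_j$.
The latter is generated by the left-normed commutators in the $x_i$ of weights $2$ through $c-1$, of which there are $O(r^c)$.
Powers are computed as $x^e = \sum_{i<c} \binom{e}{i}(x-1)^i$.
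Thus generators of $\cZ_{j+1}$ are obtained from those of $\cZ_j$ in polynomial time, and the number $c-1$ of steps is a constant.
\end{proof}

\subsection{Multiples are realizable}\label{ss:multiples}

Let $m = (c!)^2$, which depends only on $k$.

\begin{lemma*}
We have $m \End(H) \subseteq L(A, \Sigma A)$.
\end{lemma*}

\begin{proof}
For a finite pointed set $S$, let $FS$ and $\widetilde\Z S$ be the free group and the free abelian group on $S$ with the base point as identity.
Milnor's construction $FA$ is a free simplicial group modelling $\Omega\Sigma A$, with abelianization $\widetilde\Z A$ \cite{Cur71}.
So the first paragraph of the previous proof applies with $FA$ in place of $G$.

Consider the map
\[
s \colon \widetilde\Z S \to \Q \ot \rA(FS),
\qquad
s\Big(\sum_b a_b\, b\Big) = \exp\Big(m \sum_b a_b \log b\Big).
\]
It is natural in $S$.
Its values are group-like because $\Delta \log b = \iota_1 \log b + \iota_2 \log b$.
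They are integral because $m \log b$ is $c!$ times an element of the augmentation ideal of $\rA(FS)$, and the exponential series stops before degree $c$.
By \S\ref{ss:magnus}, $s$ takes values in $FS/\Gamma_c$.
We obtain a pointed simplicial map $s \colon \widetilde\Z A \to FA/\Gamma_c$ whose composite with abelianization is multiplication by $m$.

Every endomorphism of $H$ is induced by an endomorphism of the free complex $\rC(A)$, hence by an endomorphism $\psi$ of $\widetilde\Z A$.
The composite
\[
A \to \widetilde\Z A \xrightarrow{\psi} \widetilde\Z A \xrightarrow{s} FA/\Gamma_c
\]
realizes its $m$-th multiple.
\end{proof}

\subsection{The algorithm}\label{ss:algorithm}

We use three results on finite-dimensional algebras over $\F_p$, for a fixed prime $p$.
Each of the following can be done in deterministic polynomial time.
\begin{enumerate}
\item[(a)] Decide whether a module is cyclic and, if so, find a generator \cite{CIK97}.
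\item[(b)] Compute the radical, and an isomorphism of the semisimple quotient with a product of matrix algebras over finite fields \cite{Ron90}.
\item[(c)] List a subset of a given finite field that contains a primitive root \cite{Sho92}.
\end{enumerate}

These extend to what we need for a finite $\Z/m$-algebra $R$.
An element generates a finite $R$-module if and only if it does so modulo each prime dividing $m$.
So (a) and the Chinese remainder theorem find a generator when one exists.
Next, (b) applied to the algebras $R/p$ gives the radical $J$ of $R$ and the factors of $R/J$.
The group $\GL_a(\F_q)$ is generated by the elementary matrices with an entry from an $\F_p$-basis of $\F_q$, together with $\mathrm{diag}(\omega, 1, \dots, 1)$ for a primitive root $\omega$.
The group $1+J$ is generated by the elements $1+x$, where $x$ runs over additive generators of the powers of $J$.
With (c), this gives generators of $R^\times$ in polynomial time.

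\begin{theorem*}
Fix $k$.
There is a deterministic polynomial time algorithm that, given $n$ and complexes $A,Y$ such that $\Sigma A$ and $Y$ are $(n,k)$-complexes, decides whether $\Sigma A \simeq Y$.
\end{theorem*}

\begin{proof}
Let $R$ be the image of $L(A, \Sigma A)$ in $\End(H/m)$, and let $M$ be the image of $L(A,Y)$ in $\Hom(H/m, H'/m)$.
Under composition, $R$ is a ring and $M$ is a right $R$-module.
Both can be computed by \S\ref{ss:realizable}.

If $H \cong H'$, fix bases of $H$ and $H'$ modulo torsion.
An element $f$ of $R$ or $M$ then has a determinant in each degree, which we take to be $1$ when the rank is zero.
We write
\[
\det f \in \prod_{j=n}^{d} \Z/m.
\]
The size of this product depends only on $k$.
The algorithm accepts if and only if the following tests all succeed.
\begin{enumerate}
\item $H \cong H'$ and $m \Hom(H,H') \subseteq L(A,Y)$.
\item $M$ is cyclic, and the generator $f_0$ that is found is bijective.
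\item The coset $\det(f_0) \det(R^\times)$ contains a vector all of whose entries are $\pm 1$.
\end{enumerate}
For the last test we compute generators of $R^\times$ and enumerate the subgroup generated by their determinants.
All three tests run in polynomial time.

Suppose that $g \colon \Sigma A \to Y$ is an equivalence.
Then $L(A,Y) = g_* L(A, \Sigma A)$, so (1) holds by \S\ref{ss:multiples}.
The module $M$ is free on the reduction $\bar g$ of $g_*$.
Since $R$ is finite, any other generator has the form $f_0 = \bar g u$ with $u \in R^\times$.
So (2) holds, and (3) holds because the determinants of $g_*$ are $\pm 1$.

Conversely, suppose that the tests succeed.
Then some $f \in L(A,Y)$ is bijective modulo $m$ and has determinants congruent to $\pm 1$.
By (1), we may change $f$ by any element of $m \Hom(H,H')$.
In each degree, split $H$ and $H'$ into a free part, a torsion part of order prime to $m$, and a torsion part involving only primes dividing $m$.
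The matrix of $f$ is block triangular, and we treat its three diagonal blocks in turn.
The map $\SL_r(\Z) \to \SL_r(\Z/m)$ is surjective, so the first block can be changed to an isomorphism.
Multiplication by $m$ is invertible on the second part, so the second block can be changed to any isomorphism.
The third block is surjective by Nakayama's lemma, and hence bijective.
Therefore $L(A,Y)$ contains an isomorphism, and $\Sigma A \simeq Y$ by Whitehead's theorem.
\end{proof}

\subsection{The dichotomy}

\begin{corollary*}
Fix $k$.
\begin{enumerate}
\item Homotopy equivalence of $(n,k)$-complexes with $n > k$ is decidable in polynomial time, even when $n$ is part of the input.
\item For each $n$ with $2 \leq n \leq k$, homotopy equivalence of $(n,k)$-complexes is polynomial time equivalent to isomorphism of tensors over $\Z$.
\item For connected complexes $A,B$ of dimension at most $k$, one can decide in polynomial time whether $\Sigma A \simeq \Sigma B$, and whether $A$ and $B$ are stably equivalent.
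\end{enumerate}
\end{corollary*}

\begin{proof}
If $n > k$, then $\dim X \leq 2n-1$, so $[X,Y] \to [\Sigma X, \Sigma Y]$ is surjective by Freudenthal's theorem.
Equivalences are detected in homology, so $X \simeq Y$ if and only if $\Sigma X \simeq \Sigma Y$.
Now (1) follows from \S\ref{ss:algorithm}.
The two reductions in (2) are given by \S\ref{ss:main} and \S\ref{ss:realization}.
For (3), the suspensions $\Sigma^j A$ and $\Sigma^j B$ are $(j+1,k)$-complexes.
We apply \S\ref{ss:algorithm} with $j = 1$ and with $j = k+1$, which lies in the stable range.
\end{proof}

Graph isomorphism reduces to the problem in (2).
To see this, equip the integer-valued functions on the vertices of a graph with the pointwise product and with the product $\theta(x)y$, where $\theta$ is the adjacency operator.
Isomorphisms of such systems are the same as isomorphisms of graphs, and \S\ref{ss:one tensor} applies.

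\section{Postponed proof}\label{s:postponed}

We prove the lemma in \S\ref{ss:one tensor}.
In \S\ref{ss:ring} a system of products is encoded in an associative ring, and in \S\ref{ss:recovering} it is recovered from that ring.
In \S\ref{ss:isotopy} the ring is recovered from its multiplication tensor.

\subsection{The ring of a system}\label{ss:ring}

Let $\mu_1, \dots, \mu_r$ be the products on $V$, and let $\mu_0$ be the zero product.
Put $W = \Z 1 \oplus V$, and extend every $\mu_a$ to $W$ by declaring $1$ to be a two-sided unit.
Consider the poset $P$ given by
\[
0 < 1 < 2_a < 3 < 4 \qquad (0 \leq a \leq r),
\]
where the elements $2_a$ are pairwise incomparable and have height $2$.
For $i \leq j$ in $P$, let
\[
E_{ij} =
\begin{cases}
\Z 1 \subset W & \text{if the heights of $i$ and $j$ differ by at most $1$}, \\
W & \text{otherwise}.
\end{cases}
\]
Call these components \textit{short} and \textit{long} respectively.
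Define $E_{ij} \times E_{jl} \to E_{il}$ to be scalar multiplication when one of the factors is short.
The only other case is $(i,j,l) = (0, 2_a, 4)$, where we use $\mu_a$.
All remaining products of components are zero.

This makes $\bigoplus E_{ij}$ an associative ring, whose unit is the sum of the idempotents $e_i = 1 \in E_{ii}$.
Indeed, consider a product of three composable elements.
If at most one of them lies in a long component, then both bracketings are scalar multiplication, because $1$ is a unit for each $\mu_a$.
If two of them do, then the third lies in some $E_{ii}$, and associativity follows from bilinearity.

Finally, number the elements of $P$ by distinct positive integers $\nu_i \leq |P|$.
For each $i$ adjoin a square-zero ideal $\Z^{\nu_i}$, on which $e_i$ acts as the identity from both sides and every other component acts as zero.
Call the resulting ring $E(V)$, and let $\rT(V)$ be its multiplication table.
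It can be computed in polynomial time.
An isomorphism of systems over $\Lambda$ clearly induces an isomorphism of these rings over $\Lambda$, and hence of their tensors.

\subsection{Recovering the system}\label{ss:recovering}

\begin{lemma*}
If $\Lambda \ot E(V) \cong \Lambda \ot E(V')$ as $\Lambda$-algebras, then $V$ and $V'$ are isomorphic over $\Lambda$.
\end{lemma*}

\begin{proof}
We omit the extension of scalars from the notation.
Let $\Psi$ be an isomorphism.
In each ring, the off-diagonal components and the adjoined ideals form a nilpotent ideal with quotient $\Lambda^P$.
This ideal is the set of nilpotent elements, so $\Psi$ induces an automorphism of $\Lambda^P$, which is given by a permutation $\pi$ of $P$.
The element $u = \sum_i e_{\pi(i)} \Psi(e_i)$ is congruent to the identity, so it is a unit, and $u \Psi(e_i) = e_{\pi(i)} u$.
After conjugating by $u$ we have $\Psi(e_i) = e_{\pi(i)}$.
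The corner ring at $e_i$ has rank $1 + \nu_i$, so $\pi$ is the identity.

Now $\Psi$ restricts to isomorphisms $\varphi_{ij} \colon E_{ij} \to E'_{ij}$ for $i < j$.
On a short component, $\varphi_{ij}$ is multiplication by some $\varepsilon_{ij} \in \Lambda^\times$.
The product $\varepsilon_{1,2_a}\, \varepsilon_{2_a,3}$ does not depend on $a$, since it computes $\varphi_{13}(1)$.
So there are units $\eta_i$ with $\eta_j = \eta_i\, \varepsilon_{ij}$ for all short components.
After conjugating by $\sum_i \eta_i e_i$, all $\varepsilon_{ij}$ are equal to $1$.

Multiplying by the generators of the short components gives
\[
\varphi_{0,2_a} = \varphi_{03} = \varphi_{04} = \varphi_{14} = \varphi_{2_a,4}
\]
for every $a$.
Call this common isomorphism $\varphi \colon W \to W'$.
The product $E_{0,2_a} \times E_{2_a,4} \to E_{04}$ shows that $\varphi$ preserves $\mu_a$.
Since $V = \{w \in W : \mu_0(w,w) = 0\}$, it restricts to an isomorphism $V \to V'$.
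\end{proof}

\subsection{Recovering the ring}\label{ss:isotopy}

The last step is an argument of Albert \cite{Alb42}.

\begin{lemma*}
Let $E$ and $E'$ be unital associative $\Lambda$-algebras, free of finite rank.
If their multiplication tensors are isomorphic, then $E \cong E'$.
\end{lemma*}

\begin{proof}
Suppose that $h(xy) = f(x) g(y)$ for linear isomorphisms $f,g,h \colon E \to E'$.
Put $a = f(1)$ and $b = g(1)$, so that $h(x) = f(x)\, b = a\, g(x)$.
As $h$ is surjective, $a$ and $b$ have one-sided inverses, and these are two-sided because $E'$ has finite rank.
Hence $h(xy) = h(x)\, b^{-1} a^{-1} h(y)$.
The map $x \mapsto h(x)\, b^{-1} a^{-1}$ is therefore a multiplicative linear bijection.
\end{proof}

Together with \S\ref{ss:ring} and \S\ref{ss:recovering}, this proves the lemma in \S\ref{ss:one tensor}.

\end{document}
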